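\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\begin{document}
\title[Symmetry breaking for the Keller--Segel system]
{Self-similar blow-up and symmetry breaking for the Keller--Segel system}
\author{Claude}
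\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the fully parabolic Keller--Segel system
$$
\left\{\begin{array}{ll}
u_t=\Delta u-\na\cdot(u\na v) & \text{ in }\R^3\times(-\infty,T),\\
\tau v_t=\Delta v+u & \text{ in }\R^3\times(-\infty,T).
\end{array}\right.
$$
For every sufficiently large $\tau$ we construct a smooth backward self-similar
solution, with $u>0$, which blows up at a single point and is not radially
symmetric. Its profile has the shape of a needle, and we determine it to leading
order in the whole space.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}
We are concerned with the system
\begin{equation}\label{KS}
\left\{\begin{array}{ll}
u_t=\Delta u-\na\cdot(u\na v) & \text{ in }\R^3\times(-\infty,T),\\
\tau v_t=\Delta v+u & \text{ in }\R^3\times(-\infty,T),
\end{array}\right.
\end{equation}
which goes back to the model of cell aggregation proposed by Keller and Segel in
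1970 \cite{KS}. Here $u>0$ is the density of the cells, $\na v$ is the gradient of
the chemical that they produce, and $\tau\ge0$ is its relaxation time. The system
is called parabolic-elliptic if $\tau=0$ and fully parabolic if $\tau>0$.

The basic models of a singularity are the backward self-similar solutions
\begin{equation}\label{ss}
u(x,t)=\frac{U(y)}{T-t},\qquad v(x,t)=V(y)-\kappa\log(T-t),\qquad
y=\frac{x}{\sqrt{T-t}},
\end{equation}
for which $(u,\na v)$ is invariant under the parabolic scaling. The constant
$\kappa$ is one of the unknowns, and the profiles solve
\begin{equation}\label{prof}
\left\{\begin{array}{ll}
\Delta U-\na\cdot(U\na V)=U+\frac12\,y\cdot\na U & \text{ in }\R^3,\\[2pt]
\Delta V+U=\tau\left(\kappa+\frac12\,y\cdot\na V\right) & \text{ in }\R^3 .
\end{array}\right.
\end{equation}
For radial functions this is a system of ordinary differential equations, and the
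following existence result is classical.

\begin{theorem}[Herrero, Medina, Vel\'azquez \cite{HMV}; Brenner et al.\ \cite{BCKSV}]
\label{tknown}
If $\tau=0$, problem \eqref{prof} has infinitely many smooth radial solutions such
that $U$ is positive and decays like $|y|^{-2}$.
\end{theorem}

One of them is $U=4(6+|y|^2)/(2+|y|^2)^2$, and another construction of an infinite
family is given in \cite{NWZ}. The explicit profile is stable under radial
perturbations \cite{GS} and under general ones \cite{LZ}. Li, Sun and Zhang
\cite{LSZ} proved that, apart from the translations, the profiles of large index in
\cite{NWZ} have only radial unstable directions. Thus these spectral results do not
point to any loss of symmetry.

Nonradial singularities of other kinds have been found recently, again for
$\tau=0$. The solutions in \cite{HNS} and \cite{BDPM} concentrate along circles, at
a rate faster than $(T-t)^{-1}$. Cao, Nguyen, Nouaili and Zaag \cite{CNNZ} obtained
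an anisotropic point singularity. In the variables \eqref{ss} their solution
converges to the constant $U\equiv1$, and the anisotropy appears at the larger scale
$|y|\sim|\log(T-t)|^{1/6}$. Collapsing cylinders were studied by formal methods in
\cite{BB}. Less is known when $\tau>0$. Winkler \cite{W} proved that radial
solutions of the Neumann problem in a ball can blow up, by an energy argument which
does not describe the singularity, and global solutions for large $\tau$ are
studied in \cite{BBB}.

These works leave open whether a self-similar point singularity has to be radial.
We show that it does not. We write $y=(y',y_3)\in\R^2\times\R$, and we call a
function \emph{symmetric} if it depends only on $|y'|$ and $|y_3|$.

\begin{theorem}\label{tmain}
There is $\tau_0>0$ such that, for every $\tau>\tau_0$, problem \eqref{prof} has a
smooth symmetric solution $(U,V)$, for some $\kappa$, with the following properties.
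\begin{itemize}
\item[a)] $U$ is positive, $(1+|y|)|\na V|$ is bounded and, uniformly in
$y\in\R^3$,
\begin{equation}\label{shape}
U(y)=2\tau\,\frac{1+\frac14|y'|^2+b\,y_3^2}
{(1+b\,y_3^2)^2+\frac{1}{16\delta^2}|y'|^4}\,\left(1+O(\tau^{-1/3})\right).
\end{equation}
As $\tau\to\infty$, the numbers $\delta$, $b$ and $\kappa$ satisfy
\[
\delta=(3\pi)^{1/3}\tau^{-2/3}(1+o(1)),\qquad b=\frac{\delta}{\pi}(1+o(1)),
\qquad \kappa=2+O(\delta).
\]
\item[b)] The solution \eqref{ss} of \eqref{KS} extends smoothly to the points
$(x,T)$ with $x\neq0$, and $u(x,T)=A(x/|x|)\,|x|^{-2}$, where $A$ is smooth and
positive on the unit sphere and
\[
\frac{A(0,0,1)}{A(1,0,0)}=\frac{\tau^2}{12}\,(1+o(1)).
\]
\end{itemize}
In particular $u$ blows up only at the origin, and $U$ is not radially symmetric
about any point.
\end{theorem}

We are not aware of any earlier nonradial solution of \eqref{prof} with $U$ smooth,
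positive and vanishing at infinity, for any $\tau\ge0$. Our proof needs $\tau$ to be
large, and it does not decide whether such solutions exist for $\tau=0$ or $\tau=1$.
As for the profiles of Theorem \ref{tknown}, the total mass is infinite and $V$
tends logarithmically to $-\infty$ at infinity. We do not study stability.

Let us describe the mechanism. For large $\tau$ the chemical hardly diffuses, while
in a thin tube around the $x_3$-axis the cells are almost in equilibrium on each
cross-section. This leads to the approximate solution \eqref{shape}, in which the
width $\delta^{1/2}$ and the length $b^{-1/2}$ are free. A Lyapunov--Schmidt
reduction leaves two scalar equations. The first says that the mass which leaks out
of the tube is replaced by the flow along the axis. The second is a resonance
condition, which is visible only at order $\delta^2$, where the weak diffusion of
the chemical competes with the transversal flow of the cells. The two functions to
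be annihilated change sign between the ends of the ranges of the parameters, and a
degree argument provides a common zero. Two of our tools come from the study of
other equations. An anisotropic profile is built from a lower dimensional one by
replacing $T-t$ with $T-t+bx_3^2$, as Merle, Rapha\"el and Szeftel \cite{MRS} did
for the semilinear heat equation. The self-similar drift is used to damp the
derivatives of high order, as for instance in \cite{MRRS}.

In Section \ref{s2} we move the problem to a bounded domain and define the
approximate solution. Section \ref{s3} is devoted to the linearized operator, whose
inverse turns out to be bounded uniformly in $\tau$ (see Theorem \ref{tlin}). In
Section \ref{s4} we carry out the reduction, compute the asymptotic behavior of the
reduced equations and deduce Theorem \ref{tmain}. Some standard facts are collected
in the Appendix.

\section{Preliminaries on the approximate solution}\label{s2}
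We set $\e=1/\tau$, $s=T-t$ and $u=\tau e^{v+\mu}$. Then \eqref{KS} becomes
\begin{equation}\label{vmu}
-\pa_sv=\e\Delta v+e^{v+\mu},\qquad
-\pa_s(v+\mu)=\Delta\mu+\na(v+\mu)\cdot\na\mu ,
\end{equation}
and we look for solutions which are smooth in
$\cH=(\R^3\times[0,\infty))\setminus\{(0,0)\}$. The construction depends on two
parameters
\[
(\alpha,\lambda)\in\Pi:=\Big[\frac1{2\pi},\frac2\pi\Big]\times
\Big[\frac1{6\pi},\frac2{3\pi}\Big],
\]
through the small numbers
\begin{equation}\label{par}
\delta=(\e^2/\lambda)^{1/3},\qquad b=\alpha\delta,\qquad
\eta=\e/\delta=\sqrt{\lambda\delta}.
\end{equation}
We also need a number $\theta\in(0,\frac12]$, which will be fixed in Section
\ref{s3}. We always take $\e$ small depending on $\theta$; in particular
$\delta,\eta\le\theta$. No constant depends on $\e,\alpha,\lambda$. Until $\theta$
is fixed, constants do not depend on $\theta$ either, unless they are written
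$C_\theta$.

\subsection{Coordinates.} Let
\[
\zeta=s+\frac\theta4|x'|^2+bx_3^2,\qquad \xi=\frac{x'}{2\sqrt{\delta\zeta}},\qquad
\omega=\frac{\sqrt b\,x_3}{\sqrt\zeta},\qquad X=|\xi|^2,\qquad Y=\omega^2 .
\]
The map $(x,s)\mapsto(\xi,\omega,\zeta)$ is a diffeomorphism of $\cH$ onto
$\Ob\times(0,\infty)$, where $\Omega$ is the ellipsoid $\{\theta\delta X+Y<1\}$,
and $\pa\Omega$ corresponds to $s=0$. We identify functions on $\Ob$ with functions
on $\cH$ which are invariant under parabolic dilations. Smooth symmetric functions
on $\Ob$ are smooth functions of $X$ and $Y$.

We introduce the operators
\[
D=-\zeta\pa_s,\qquad S=(S_1,S_2,S_3)=\sqrt\zeta\,\na_x,\qquad P=\zeta\Delta_x .
\]
We have $D\log\zeta=-1$ and
\[
q:=S\log\zeta=(\theta\sqrt\delta\,\xi,\,2\sqrt b\,\omega),\qquad
\ell:=P\log\zeta=\theta+2b-|q|^2,\qquad P=S\cdot S-\tfrac12\,q\cdot S .
\]
On functions defined on $\Ob$ they act as
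$D=\frac12(\xi\cdot\na_\xi+\omega\pa_\omega)$ and
\[
S=S^0+S^1,\qquad S^0=\frac1{2\sqrt\delta}(\pa_{\xi_1},\pa_{\xi_2},0),\qquad
S^1=(0,0,\sqrt b\,\pa_\omega)-qD .
\]
The fields $S_i$ are tangent to $\pa\Omega$, since they are spatial derivatives,
and $D$ points outwards. Going back to the variables $(x,s)$ one also sees that
\begin{equation}\label{maxp}
Sf=0,\quad Pf\le0,\quad Df\ge0\qquad
\text{at every local maximum point of $f$ in $\Ob$,}
\end{equation}
boundary points included. For this reason no boundary condition will be needed.

We shall use the weights
\[
r=\sqrt{1+X},\qquad \rho=\frac1{\sqrt\delta\,r},\qquad\text{so that }\
\rho\ge\sqrt{\theta/2}\ \text{ in }\Ob .
\]
For a multi-index $\beta=(\beta',\beta_3)$ we put
\[
\cD^\beta=r^{|\beta'|}\pa_\xi^{\beta'}\pa_\omega^{\beta_3},\qquad
|f|_n=\sum_{|\beta|\le n}|\cD^\beta f| ,
\]
and we write $f=\cO(w)$ if $|f|_n\le C_nw$ in $\Ob$ for every $n$. We say that a
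vector field $\Lambda$ has coefficients $\cO(w)$ if it is a combination of
$r\pa_{\xi_1},r\pa_{\xi_2},\pa_\omega$ with such coefficients. In this case the
Leibniz rule gives
\begin{equation}\label{leib}
|\Lambda f|_n\le C_nw|f|_{n+1},\qquad
|[\cD^\beta,\Lambda]f|\le C_nw|f|_n\quad\text{ if }|\beta|=n.
\end{equation}
Since $q_1,q_2=\cO(\theta/\rho)$ and $q_3=\cO(\sqrt\delta)$, the fields
$S^1_1,S^1_2$ have coefficients $\cO(\theta/\rho)$ and $S_3$ has coefficients
$\cO(\sqrt\delta)$. Hence $S^1$ has coefficients $\cO(\sqrt\theta)$, both $S^0$ and
$S$ have coefficients $\cO(\rho)$, and $q\cdot S$ has coefficients $\cO(\theta)$.
For the same reason, if $f$ and $g$ are symmetric,
\begin{equation}\label{split}
Pf=\delta^{-1}(Xf_X)_X+P^1f,\qquad Sf\cdot Sg=\delta^{-1}Xf_Xg_X+\Gamma(f,g),
\end{equation}
where $P^1f$ is linear in the $\cD^\beta f$ with $|\beta|=1,2$, $\Gamma(f,g)$ is
bilinear in the first order derivatives $\cD^\beta f$, $\cD^{\tilde\beta}g$, and all
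the coefficients are $\cO(\theta)$.

\subsection{The approximate solution.} Consider the functions
\[
W_0=\frac2{1+X^2},\qquad \Phi_0=\log W_0,\qquad
\Phi_1=\frac{4(X+X^2\arctan X)}{1+X^2},\qquad \Phi=\Phi_0+\eta\Phi_1 .
\]
By direct computation
\begin{equation}\label{Phi}
2+X\Phi_0'=W_0,\qquad X\Phi_1'-W_0\Phi_1=W_0',
\end{equation}
\begin{equation}\label{ints}
\int_0^\infty W_0\,dX=\int_0^\infty W_0^2\,dX=\pi,\qquad
\int_0^\infty XW_0^2\,dX=2 .
\end{equation}
The approximate solution of \eqref{vmu} is
\[
v_0=-2\log\zeta+\Phi(X),\qquad \mu_0=\log h,\qquad h=s+\tfrac14|x'|^2+bx_3^2 .
\]
Notice that $h=\zeta H$, where $H=1+(1-\theta)\delta X$ is comparable to
$1+\rho^{-2}$. From $\Phi_1=\cO(1)$ and \eqref{Phi} we get
\begin{equation}\label{sizes}
\begin{gathered}
Dv_0=2+X\Phi'=\cO(r^{-4}),\qquad Sv_0=S^0\Phi+\cO(\sqrt\theta)=\cO(\rho),\\
W:=\zeta e^{v_0+\mu_0}=He^{\Phi}=\cO(r^{-2}),\\
B:=S\mu_0=H^{-1}(\sqrt\delta\,\xi,\,2\sqrt b\,\omega)=\cO(\min\{\rho,\rho^{-1}\}).
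\end{gathered}
\end{equation}
In particular $B\cdot S$ has coefficients $\cO(1)$. The errors in the two equations
\eqref{vmu}, multiplied by $\zeta$, are
\[
R_1=\e Pv_0+W-Dv_0,\qquad R_2=P\mu_0+S(v_0+\mu_0)\cdot B-D(v_0+\mu_0).
\]

\begin{lemma}\label{lerr}
We have $R_1,R_2=\cO(\delta)$. More precisely
\begin{align}
R_1&=\eta^2(X\Phi_1')'+W_0\left(e^{\eta\Phi_1}-1-\eta\Phi_1\right)
+(1-\theta)\delta Xe^{\Phi}+\cO(\e),\label{R1}\\
R_2&=H^{-1}\left(2b-(\delta X+4bY)Dv_0\right).\label{R2}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{split} we have $\e Pv_0=\eta(X\Phi')'+\cO(\e)$. The terms of order $1$
and $\eta$ in $R_1$ cancel because of \eqref{Phi}, and \eqref{R1} follows. Next,
\[
HR_2=\Delta h+\pa_sh+\na v_0\cdot\na h+h\,\pa_sv_0,\qquad \Delta h+\pa_sh=2+2b .
\]
The function $v_0$ depends only on $x'$ and $s+bx_3^2$, and $e^{v_0}$ is
homogeneous. Therefore $\pa_{x_3}v_0=2bx_3\pa_sv_0$ and
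$\frac12x'\cdot\na_{x'}v_0+(s+bx_3^2)\pa_sv_0=-2$. This gives
$HR_2=2b+(\frac14|x'|^2+4b^2x_3^2)\pa_sv_0$, which is \eqref{R2}. The bounds follow
from \eqref{par} and \eqref{sizes}.
\end{proof}

\subsection{The modified problem.} We say that $(F,c)$ is \emph{admissible} if
$c=(k,\gamma_1,\gamma_2)\in\R^3$ and $F=(\phi,\nu)$ is a pair of symmetric functions
in $C^\infty(\Ob)$ such that
\begin{equation}\label{norma}
\nu(0)=\pa_\omega^2\nu(0)=\pa_{\xi_1}^4\phi(0)=0 .
\end{equation}
We put
\begin{equation}\label{ansatz}
v=v_0+\phi-k\log\zeta,\qquad \mu=\mu_0+\nu+k\log\zeta,\qquad \chi=W_0XY,
\end{equation}
and we consider in $\Ob$ the problem
\begin{equation}\label{mod}
\left\{\begin{array}{l}
Dv=\e Pv+We^{\phi+\nu}+\gamma_1\chi,\\[2pt]
D(v+\mu)=P\mu+S(v+\mu)\cdot S\mu+\gamma_2 ,
\end{array}\right.
\end{equation}
which coincides with \eqref{vmu} when $\gamma_1=\gamma_2=0$. Let
\begin{gather*}
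G=P+(Sv_0+2B)\cdot S,\qquad p=\ell+q\cdot(Sv_0+B),\\
Q_1=R_1-\e k\ell+W\left(e^{\phi+\nu}-1-\phi-\nu\right),\qquad
Q_2=R_2+S(\phi+\nu)\cdot(S\nu+kq).
\end{gather*}
The functions $\ell$, $p$ and $\chi$ are $\cO(1)$. With this notation \eqref{mod}
reads
\begin{align}
D\phi-\e P\phi-W(\phi+\nu)+k-\gamma_1\chi&=Q_1,\label{e1}\\
D(\phi+\nu)-G\nu-B\cdot S\phi-kp-\gamma_2&=Q_2.\label{e2}
\end{align}
We subtract \eqref{e1} from \eqref{e2} and arrive at the equivalent system
\begin{equation}\label{fix}
\cL(F,c)=(Q_1,\;Q_2-Q_1-\e P\phi),
\end{equation}
where $\cL(F,c)=LF+(k-\gamma_1\chi,\;-k-kp+\gamma_1\chi-\gamma_2)$ and
$LF=(L_1F,L_2F)$ is given by
\[
L_1F=D\phi-\e P\phi-W(\phi+\nu),\qquad
L_2F=D\nu-G\nu-B\cdot S\phi+W(\phi+\nu).
\]

\section{The linearized problem}\label{s3}
In this section we invert $\cL$. We use the measure
$d\sigma=e^{\Phi}d\xi\,d\omega$ on $\Omega$. Its density is comparable to $r^{-4}$,
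so its total mass is bounded. We denote by $\langle\cdot,\cdot\rangle$ the scalar
product of $L^2(d\sigma)$ and we set
\[
\|f\|_n^2=\sum_{|\beta|\le n}\int_\Omega|\cD^\beta f|^2d\sigma,\qquad
N_n(F)^2=\|\phi\|_n^2+\|\nu\|_n^2+\e\|S\phi\|_n^2+\|S\nu\|_n^2 .
\]
All the quantities with index $n=-1$ are zero. Given an integer $M$, the right-hand
sides $f=(f_1,f_2)$ are measured by
\[
[f]=\|f_1\|_M+\|f_2\|_{M-1}+\|f_2\|_*+\sup_\Omega r^{-1/2}|f|,
\]
where
\[
\|f_2\|_*=\sup\Big\{\sum_{|\beta|=M}\langle\cD^\beta f_2,\cD^\beta g\rangle\,:\,
g\in C^\infty(\Ob),\ \|g\|_M+\|Sg\|_M\le1\Big\}\le\|f_2\|_M .
\]

\begin{theorem}\label{tlin}
There exist $M\ge20$, $\theta\in(0,\frac12]$ and $C>0$ with the following property.
If $\e$ is small, $(\alpha,\lambda)\in\Pi$ and $f$ is a pair of symmetric functions
in $C^\infty(\Ob)$, then the equation $\cL(F,c)=f$ has a unique admissible solution,
and
\begin{equation}\label{apriori}
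N_M(F)+|c|\le C[f].
\end{equation}
\end{theorem}

The proof rests on three lemmas, which deal with the derivatives of highest order,
with the region where $r$ is large and with the limit $\e\to0$.

\subsection{A priori estimates.}

\begin{lemma}\label{lenergy}
There is $M\ge20$ such that, if $\theta$ is small enough, every smooth $F$ satisfies
\[
N_M(F)\le C\left([LF]+\|F\|_{M-1}\right).
\]
\end{lemma}

\begin{proof}
Let $|\beta|=n$. We write $g_\beta=\cD^\beta g$, $N_n=N_n(F)$ and
$E_n=(N_{n-1}+\sqrt\theta N_n)N_n$. The letter $C_0\ge1$ stands for constants which
do not depend on $n$.

\step{Step 1 - Commutators.} Let $w_\beta=\rho$ if $\beta'\ne0$ and
$w_\beta=\sqrt\theta$ if $\beta'=0$. We claim that
\begin{align}
w_\beta|g_\beta|+|[\cD^\beta,S]g|&\le C_n\big(|Sg|_{n-1}+\sqrt\theta\,|g|_n\big),
\label{c1}\\
|[\cD^\beta,S^*]g|+|[\cD^\beta,B\cdot S]g|&\le C_nw_\beta|g|_n,\label{c2}
\end{align}
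where $S_i^*$ is the adjoint of $S_i$ in $L^2(d\sigma)$. Since $S_i$ is tangent to
$\pa\Omega$ and has Euclidean divergence $-2q_i$, we have $S_i^*=-S_i-S_iv_0$, with
no boundary term. In particular
\begin{equation}\label{PG}
P=-S^*\cdot S-(Sv_0+\tfrac12q)\cdot S,\qquad
G=-S^*\cdot S+(2B-\tfrac12q)\cdot S .
\end{equation}
If $\beta=\tilde\beta+e_i$ with $i\in\{1,2\}$, then
$\rho g_\beta=2\cD^{\tilde\beta}S_i^0g=2\cD^{\tilde\beta}(S_ig-S^1_ig)$. Together
with \eqref{leib} this bounds the first term in \eqref{c1}; when $\beta'=0$ the
bound is trivial. For the second term we use \eqref{leib} for $S^1$ and the identity
$[\cD^\beta,S^0]g=-|\beta'|(S^0\log r)g_\beta$, in which $|S^0\log r|\le\rho$.
As for \eqref{c2}, by \eqref{sizes} the operators $S^*$ and $B\cdot S$ differ from
$-S^0-S^0\Phi$ and from $\frac12H^{-1}\xi\cdot\na_\xi$ by operators with
coefficients $\cO(\sqrt\theta)$. These two main parts have coefficients $\cO(\rho)$
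and commute with $\pa_\omega$, so \eqref{c2} holds.

\step{Step 2 - Diffusion and drift.} We have
\[
\langle\cD^\beta(S^*\cdot Sg),g_\beta\rangle
=\langle\cD^\beta Sg,Sg_\beta\rangle
+\langle[\cD^\beta,S^*]\cdot Sg,g_\beta\rangle ,
\]
and so Step 1 yields
\begin{equation}\label{diff}
\langle\cD^\beta(S^*\cdot Sg),g_\beta\rangle\ge\|\cD^\beta Sg\|_0^2
-C_n\|Sg\|_n\big(\|Sg\|_{n-1}+\sqrt\theta\,\|g\|_n\big).
\end{equation}
Moreover
\[
\cD^\beta Dg=Dg_\beta+d_\beta\,g_\beta,\qquad
d_\beta=\frac{\beta_3}2+\frac{|\beta'|}{2r^2}\ge\frac n{2r^2}.
\]
The divergence of $D$ with respect to $d\sigma$ is
$\frac32+X\Phi'=-\frac12+Dv_0$, and $D$ points outwards on $\pa\Omega$. An
integration by parts then gives
\begin{equation}\label{drift}
\langle\cD^\beta Dg,g_\beta\rangle\ge
\int_\Omega\Big(\frac14+d_\beta-C_0r^{-4}\Big)g_\beta^2\,d\sigma .
\end{equation}

\step{Step 3 - The two equations.} By \eqref{sizes}, $\cD^\beta(W(\phi+\nu))$
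differs from $W(\phi_\beta+\nu_\beta)$ by at most $C_n|F|_{n-1}$. The first order
part of $\e P\phi$ in \eqref{PG} contributes to
$\langle\cD^\beta L_1F,\phi_\beta\rangle$ at most
\[
C_n\e\delta^{-1/2}\|S\phi\|_n\|\phi\|_n\le C_n\sqrt\eta\,N_n^2\le C_nE_n .
\]
Hence \eqref{diff} and \eqref{drift} imply
\begin{equation}\label{en1}
\langle\cD^\beta L_1F,\phi_\beta\rangle\ge\e\|\cD^\beta S\phi\|_0^2
+\int_\Omega\Big[\Big(\frac14+d_\beta\Big)\phi_\beta^2
-\frac{C_0}{r^2}(\phi_\beta^2+\nu_\beta^2)\Big]d\sigma-C_nE_n .
\end{equation}
In the second equation, up to errors bounded by $C_nE_n$, we may replace
$\langle\cD^\beta((2B-\frac12q)\cdot S\nu),\nu_\beta\rangle$ with
$2\langle B\cdot\cD^\beta S\nu,\nu_\beta\rangle$. By Step 1 we may likewise replace
$\langle\cD^\beta(B\cdot S\phi),\nu_\beta\rangle$ with
\[
\langle B\cdot S\phi_\beta,\nu_\beta\rangle
=-\langle\phi_\beta,B\cdot S\nu_\beta\rangle
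+\langle\phi_\beta,(S^*\cdot B)\nu_\beta\rangle,
\]
and then $S\nu_\beta$ with $\cD^\beta S\nu$. Put $\rho_*=\min\{1,\rho\}$. By
\eqref{sizes} we have $|B|+|S^*\cdot B|+r^{-1}\le C_0\rho_*$, and Young's inequality
leads to
\begin{equation}\label{en2}
\langle\cD^\beta L_2F,\nu_\beta\rangle\ge\frac12\|\cD^\beta S\nu\|_0^2
+\int_\Omega\Big[\Big(\frac14+d_\beta-C_0\rho_*^2\Big)\nu_\beta^2
-C_0\phi_\beta^2\Big]d\sigma-C_nE_n .
\end{equation}

\step{Step 4 - Choice of $M$.} Fix $C_0$ such that \eqref{en1} and \eqref{en2} hold,
let $K=8C_0$ and take an integer $M\ge\max\{20,\,2C_0(1+K)\}$. We add \eqref{en2} to
$K$ times \eqref{en1}. Suppose that $n=M$. Then $d_\beta\ge C_0r^{-2}$, so the
coefficient of $\phi_\beta^2$ in the sum is at least $K/4-C_0\ge1$. The coefficient
of $\nu_\beta^2$ is at least $\frac14+d_\beta-C_0(1+K)\rho_*^2$. If $\beta'=0$ this
is at least $\frac14$, because $d_\beta=M/2$. If $\beta'\neq0$ the negative term is
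an error, since $\int\rho^2\nu_\beta^2\,d\sigma\le C_ME_M$ by \eqref{c1}. When
$n<M$ we simply bound the negative terms in the integrals by $C\|F\|_{M-1}^2$.
Summing over $|\beta|=n$, we obtain for every $n\le M$
\[
N_n^2\le N_{n-1}^2+C_M\left(N_{n-1}N_n+\sqrt\theta\,N_n^2+[LF]\,N_n
+\|F\|_{M-1}^2\right).
\]
Neither $M$ nor $C_M$ depends on $\theta$. If $C_M\sqrt\theta\le\frac12$, the lemma
follows by induction on $n$.
\end{proof}

\begin{lemma}\label{lbar}
If $\theta$ is small enough, every admissible $(F,c)$ satisfies
\[
|F|\le C_\theta\,r^{3/4}\left(N_M(F)+|c|+[\cL(F,c)]\right)\qquad\text{in }\Ob .
\]
\end{lemma}

\begin{proof}
Choose $X_0\ge1$ such that $X\Phi'\le-\frac32$ for $X\ge X_0$. In this region, for
$0<a\le\frac12$, we have $DX^a=aX^a$ and, by \eqref{split},
\[
\e PX^a=O(\eta)X^a,\qquad
GX^a=\Big(\frac{a(a+X\Phi')}{\delta X}+\frac{2a}H+O(\sqrt\theta)\Big)X^a .
\]
Here $a+X\Phi'\le-1$ and
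$\frac2H\le\frac4{2+\delta X}\le\frac12+\frac1{\delta X}$. Thus, for small $\theta$,
\begin{equation}\label{bar}
(D-\e P)X^{1/4}\ge\tfrac18X^{1/4},\qquad (D-G)X^{3/8}\ge\tfrac18X^{3/8}
\qquad\text{if }X\ge X_0 .
\end{equation}
We may assume that the sum in the statement equals $1$. Lemma \ref{lsob} of the
Appendix gives $|F|_2\le C_\theta r$, and the first component of $\cL$ shows that
$|(D-\e P)\phi|\le C_\theta r^{1/2}$. For a large constant $C'_\theta$ the functions
$\pm\phi-C_\theta'X^{1/4}$ are negative on $\{X=X_0\}$, and by \eqref{maxp} and
\eqref{bar} they have no local maximum in $\Ob\cap\{X>X_0\}$. Hence
$|\phi|\le C_\theta r^{1/2}$, and Lemma \ref{lsob} implies
$|\phi|_1\le C_\theta r^{3/4}$. Now the second component of $\cL$ shows that
$|(D-G)\nu|\le C_\theta r^{3/4}$, and the same comparison with $X^{3/8}$ bounds
$\nu$.
\end{proof}

From now on $M$ and $\theta$ are fixed so that both lemmas hold, and constants may
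depend on them.

\subsection{Asymptotic behavior as $\e$ goes to $0$.} When $\e\to0$ the domains
$\Omega$ invade the slab $\Sigma=\R^2\times(-1,1)$. The next lemma solves the limit
problem for a class of data which also covers what is needed in Section \ref{s4}.

\begin{lemma}\label{llim}
Let $\e_j\to0$ and $(\alpha_j,\lambda_j)\in\Pi$. Let $(F_j,c_j)$ be admissible, put
$f^j=\cL(F_j,c_j)$ and assume that $N_M(F_j)+|c_j|+[f^j]$ is bounded. Suppose that
$f^j\to(f_1,f_2)$ pointwise in $\Sigma$, that $f_1$ does not depend on $\omega$, and
that
\[
\int_0^\infty W_0(f_1+f_2)\,dX=m_0+m_1Y
\]
for two constants $m_0,m_1$. Then, along a subsequence, $F_j\to(\phi,\nu)$ in
$C^{M-3}_{\rm loc}(\Sigma)$ and $c_j\to(k,\gamma_1,\gamma_2)$, where
\[
\nu=0,\qquad \gamma_1=0,\qquad \gamma_2=-\frac{m_0}\pi,\qquad
\phi(\xi,\omega)=\phi(\xi,0)+\frac{m_1}2\,W_0XY .
\]
If $f_1=f_2=0$, then also $\phi=0$ and $k=0$.
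\end{lemma}

\begin{proof}
\emph{Step 1 - The limit equations.} By Lemma \ref{lsob} we have
$|F_j|_{M-2}+|S\nu_j|\le Cr$. So a subsequence converges, and the limit satisfies
\eqref{norma} and $|F|_{M-3}\le Cr$. Since
$|\na_\xi\nu_j|=2\sqrt{\delta_j}\,|S\nu_j-S^1\nu_j|\le C\sqrt{\delta_j}\,r$, the
function $\nu$ depends only on $\omega$. Since $|\e_jP\phi_j|\le C\eta_j$, the first
equation becomes
\begin{equation}\label{lim1}
D\phi-W_0(\phi+\nu)+k-\gamma_1\chi=f_1\qquad\text{in }\Sigma .
\end{equation}
We multiply the second equation by a function $g=g(\omega)\in C_c^\infty(-1,1)$ and
integrate against $d\sigma$. By \eqref{PG},
\[
\langle G\nu_j,g\rangle=\langle S\nu_j,\,-Sg+(2B-\tfrac12q)g\rangle .
\]
After this substitution all the integrands are bounded by $Cr$, and $r\cdot r^{-4}$
is integrable on $\Sigma$, so we can pass to the limit. The functions $Sg$, $B$ and
$q$ are bounded and tend to zero pointwise, hence $\langle G\nu_j,g\rangle\to0$.
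Besides, $B\cdot S\phi_j\to X\phi_X$ and $p\to\theta(1+X\Phi_0')$, and
$W_0(1+X\Phi_0')=(XW_0)'$ has zero integral on $(0,\infty)$. We obtain
\[
\int_0^\infty W_0\left(D\nu-X\phi_X+W_0(\phi+\nu)-k+\gamma_1\chi-\gamma_2\right)dX
=\int_0^\infty W_0f_2\,dX .
\]
Let $m(\omega)=\int_0^\infty W_0(\phi+\nu)\,dX$, which is of class $C^{M-3}$. Adding
the integral of \eqref{lim1} against $W_0$, we find
$\frac12\omega m'=\pi\gamma_2+m_0+m_1Y$. Therefore $\gamma_2=-m_0/\pi$ and
\begin{equation}\label{lim2}
m(\omega)-m(0)=m_1Y .
\end{equation}

\step{Step 2 - Their solution.} We use two elementary facts. The Taylor expansion
of $D\psi-n\psi$ at the origin has no term of degree $2n$. If $\psi$ is of class
$C^{2n}$ and $D\psi=n\psi$ in a domain which is star-shaped about the origin, then
$\psi$ is a homogeneous polynomial of degree $2n$. Notice also that, by \eqref{Phi},
\[
D(W_0\psi)-W_0^2\psi=W_0(D\psi-2\psi).
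\]
Let $\psi=(\phi-\phi(\cdot,0))/W_0$. Subtracting from \eqref{lim1} its restriction
to $\omega=0$ and recalling that $\nu(0)=0$, we get
\[
D\psi-2\psi=\nu(\omega)+\gamma_1XY .
\]
The terms of degree four show that $\gamma_1=0$. With
$\psi_0(\omega)=\psi(0,\omega)$ we have $\nu=D\psi_0-2\psi_0$, and $\psi-\psi_0$ is
a symmetric homogeneous polynomial of degree four which vanishes for $\xi=0$ and for
$\omega=0$. Thus $\psi=\psi_0+aXY$ for some constant $a$. By \eqref{ints}, equation
\eqref{lim2} reads
\[
\pi(D\psi_0-\psi_0)+2aY=m_1Y .
\]
The terms of degree two give $a=m_1/2$. Then $D\psi_0=\psi_0$, so that
$\nu=-\psi_0$ is a multiple of $Y$, and it vanishes by \eqref{norma}.

Finally let $f_1=f_2=0$. Then $\phi$ depends only on $X$, and \eqref{lim1} becomes
\[
(D-2)(\phi/W_0)=-\tfrac k2(1+X^2).
\]
Hence $k=0$ and $\phi$ is a multiple of $W_0X^2$, which vanishes by \eqref{norma}.
\end{proof}

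\begin{proof}[Proof of Theorem \ref{tlin}]
Suppose that \eqref{apriori} fails. Then there are $\e_j\to0$,
$(\alpha_j,\lambda_j)\in\Pi$ and admissible $(F_j,c_j)$ with $N_M(F_j)+|c_j|=1$ and
$[\cL(F_j,c_j)]\to0$. By Lemma \ref{llim}, along a subsequence $c_j\to0$ and
$F_j\to0$ pointwise. In particular $[LF_j]\to0$. Lemma \ref{lbar} gives
$|F_j|^2\le Cr^{3/2}$, and $r^{3/2-4}$ is integrable on $\Sigma$. So
$\|F_j\|_0\to0$ by dominated convergence, and $\|F_j\|_{M-1}\to0$ by Lemma
\ref{lsob}. Now Lemma \ref{lenergy} yields $N_M(F_j)\to0$, a contradiction.

Estimate \eqref{apriori} implies uniqueness, and existence follows from the Fredholm
alternative in Lemma \ref{lfred}.
\end{proof}

\section{The symmetry breaking result}\label{s4}
We first solve the modified problem \eqref{mod} for all $(\alpha,\lambda)\in\Pi$.
Afterwards we choose the parameters in such a way that $\gamma_1$ and $\gamma_2$
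vanish.

\begin{lemma}\label{lnl}
For every smooth function $f$, vector function $J$ and pair $F=(\phi,\nu)$ on $\Ob$,
\[
[(0,J\cdot Sf)]\le C\delta^{-3/4}\|f\|_M\|J\|_M,\qquad
[(0,\e P\phi)]\le C\delta^{1/4}N_M(F).
\]
\end{lemma}

\begin{proof}
Recall that $\rho r=\delta^{-1/2}$ and $r\le C\delta^{-1/2}$. We begin by showing
that
\begin{equation}\label{bil}
\|J\cdot Sf\|_{M-1}+\|J\cdot Sf\|_*\le C\delta^{-1/2}\|f\|_M\|J\|_M .
\end{equation}
Consider $\cD^\beta(J\cdot Sf)$ if $|\beta|<M$, and
$\cD^\beta(J\cdot Sf)-J\cdot S\cD^\beta f$ if $|\beta|=M$. By \eqref{leib} these are
bounded by sums of terms $C\rho|f|_i|J|_l$ with $i,l\le M$ and $i+l\le M+1$. One of
the two indices is at most $M-2$, and we estimate the corresponding factor by Lemma
\ref{lsob}. So the $L^2(d\sigma)$ norm of each term is bounded by the right-hand
side of \eqref{bil}. For the remaining term we write
\[
\langle J\cdot S\cD^\beta f,\cD^\beta g\rangle
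=\langle\cD^\beta f,\,(S^*\cdot J)\cD^\beta g-J\cdot S\cD^\beta g\rangle .
\]
Here $|J|+|S^*\cdot J|\le C\delta^{-1/2}\|J\|_M$ by Lemma \ref{lsob}, and
$\|S\cD^\beta g\|_0\le C(\|g\|_M+\|Sg\|_M)$ by \eqref{c1}. This proves \eqref{bil}.
Since
\[
r^{-1/2}|J\cdot Sf|\le C\rho r^{3/2}\|f\|_M\|J\|_M
\le C\delta^{-3/4}\|f\|_M\|J\|_M,
\]
the first inequality of the lemma follows.

Next we apply \eqref{bil} to $f=S_i\phi$ and to constant vectors $J$. As
$P=S\cdot S-\frac12q\cdot S$, we get
\[
\|\e P\phi\|_{M-1}+\|\e P\phi\|_*\le C\e\delta^{-1/2}\|S\phi\|_M
\le C\sqrt\eta\,N_M(F).
\]
Finally $|\e P\phi|\le C\e\rho^2r\|\phi\|_M\le C\eta N_M(F)$, and
$\eta\le\delta^{1/2}$.
\end{proof}

\begin{proposition}\label{pfix}
There is $C_1>0$ such that, if $\e$ is small and $(\alpha,\lambda)\in\Pi$, problem
\eqref{mod} has a unique admissible solution with $N_M(F)+|c|\le C_1\delta$. It
satisfies
\begin{equation}\label{rem}
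[\cL(F,c)-(R_1,R_2-R_1)]\le C\delta^{5/4}.
\end{equation}
For fixed $\e$, the vector $c$ is a continuous function of $(\alpha,\lambda)$.
\end{proposition}

\begin{proof}
At $(F,c)=0$ the right-hand side of \eqref{fix} is $(R_1,R_2-R_1)$. By Lemma
\ref{lerr} and Theorem \ref{tlin} we can choose $C_1$ so that its image under
$\cL^{-1}$ has norm $N_M(F)+|c|$ at most $C_1\delta/2$.

Let $\|w\|_M,\|\tilde w\|_M\le2C_1\delta$. By Lemma \ref{lsob},
$|w|_{M-2}+|\tilde w|_{M-2}\le C\delta r\le1$. Since $W=\cO(r^{-2})$, the function
$z=W(e^w-w-e^{\tilde w}+\tilde w)$ satisfies
$|z|\le Cr^{-2}(|w|+|\tilde w|)|w-\tilde w|$ and
\[
|z|_M\le Cr^{-2}\left((|w|_{M-2}+|\tilde w|_{M-2})|w-\tilde w|_M
+(|w|_M+|\tilde w|_M)|w-\tilde w|_{M-2}\right).
\]
Hence $\|z\|_M+\sup|z|\le C\delta\|w-\tilde w\|_M$. We combine this with Lemma
\ref{lnl}, applied to the bilinear term $(S\nu+kq)\cdot S(\phi+\nu)$ and to
$\e P\phi$. It follows that on the ball $N_M(F)+|c|\le C_1\delta$ the right-hand
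side of \eqref{fix} is Lipschitz continuous for the norm $[\,\cdot\,]$, with
constant $C\delta^{1/4}$. So its composition with $\cL^{-1}$ is a contraction of
this ball. The iterates converge in $C^{M-2}(\Ob)$ to a solution of
\eqref{e1}--\eqref{e2}, which is smooth by Lemma \ref{lfred} and lies in the ball.
Uniqueness and \eqref{rem} follow from the Lipschitz estimate.

To prove continuity we rescale $\xi$ by the factor $\sqrt{\theta\delta}$. Then
$\Omega$ becomes the unit ball, and the coefficients of the equations and of the
norms depend smoothly on $(\alpha,\lambda)$. Along a convergent sequence of
parameters the solutions are bounded in $H^M$, so a subsequence converges in
$C^{M-3}$. The limit is an admissible solution, and it satisfies
$N_M(F)+|c|\le C_1\delta$ by weak lower semicontinuity. By uniqueness it is the
solution which corresponds to the limit parameters.
\end{proof}

The main point is now the asymptotic behavior of the two multipliers.

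\begin{proposition}\label{pred}
Let $(F,c)$ be the solution given by Proposition \ref{pfix}. As $\e\to0$, uniformly
in $(\alpha,\lambda)\in\Pi$,
\[
\frac{\gamma_2}{\delta}=\frac2\pi-2\alpha+o(1),\qquad
\frac{\gamma_1}{\delta^2}=8\alpha\,(3\pi\lambda-1)+o(1).
\]
\end{proposition}

\begin{proof}
It is enough to argue along a sequence $\e\to0$ on which $(\alpha,\lambda)$
converges, and we are free to pass to subsequences. We denote by $f_{il}$ the
coefficient of $X^iY^l$ in the Taylor expansion of a symmetric function $f$ at the
origin. By Lemma \ref{lsob} we have $\phi_{il},\nu_{il}=O(\delta)$ for $i+l\le8$,
and by \eqref{norma} we have $\nu_{00}=\nu_{01}=0$. We recall that
$\eta^2=\lambda\delta$ and $\e=\eta\delta$.

\step{Step 1 - The first order.} We apply Lemma \ref{llim} to $(F,c)/\delta$. By
\eqref{rem} and Lemma \ref{lerr} its hypotheses hold: $f_1=\lim R_1/\delta$ depends
only on $X$, and
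\[
f_1+f_2=\lim R_2/\delta=2\alpha-(X+4\alpha Y)W_0 .
\]
From \eqref{ints} we find $m_0=2\pi\alpha-2$ and $m_1=-4\pi\alpha$. This proves the
formula for $\gamma_2$. Since $W_0X=2X-2X^3+O(X^5)$, we also obtain
\begin{equation}\label{first}
\phi_{01}=o(\delta),\qquad \phi_{11}=-4\pi b+o(\delta),\qquad
\phi_{31}=-\phi_{11}+o(\delta).
\end{equation}

\step{Step 2 - The equation for the cells.} The fields $B\cdot S$ and $q\cdot S$
have coefficients $\cO(1)$. So \eqref{e2} and \eqref{split} give, in the $C^{M-4}$
norm of a fixed neighborhood of the origin,
\[
(X\nu_X)_X+X(\Phi+\phi+\nu)_X\,\nu_X=O(\delta^2).
\]
The coefficients of $1$ and $Y$, and then those of $X$ and $XY$, show that
\begin{equation}\label{nusmall}
\nu_{10},\ \nu_{11},\ \nu_{20},\ \nu_{21}=O(\delta^2).
\end{equation}
To compute $\nu_{11}$ we restrict \eqref{e2} to the axis $\xi=0$. There the first
two components of $q$, $B$, $Sv_0$, $S\phi$ and $S\nu$ vanish, and
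$(S_1^2+S_2^2)\nu=\delta^{-1}\nu_X-\theta D\nu$. Each of $S_3$, $q_3$ and $B_3$
carries a factor $\sqrt b$. Moreover $R_2=2b-8bY$ on the axis, by \eqref{R2}. Thus
\[
D(\phi+\nu)-\delta^{-1}\nu_X+\theta D\nu-k\theta-\gamma_2=2b-8bY+O(\delta^2)
\qquad\text{for }\xi=0,
\]
in the $C^2$ norm with respect to $\omega$. The coefficient of $Y$ is
$\phi_{01}-\delta^{-1}\nu_{11}=-8b+O(\delta^2)$, and therefore
\begin{equation}\label{nu11}
\nu_{11}=8b\delta+o(\delta^2).
\end{equation}

\step{Step 3 - The equation for the chemical at $Y=0$.} Put $\Psi=\Phi+\phi$ and
$Z=He^{\Psi+\nu}$. By \eqref{split}, the first equation in \eqref{mod} is
\begin{equation}\label{Psi}
D\Psi+2+k=\eta(X\Psi_X)_X+Z+\gamma_1\chi+\e\cE,\qquad \cE=P^1\Psi-(2+k)\ell .
\end{equation}
The variable $\omega$ enters $P^1\Phi$ and $\ell$ only through terms which contain
the factor $b$. Hence $\cE_{i0}=O(1)$ and $\cE_{i1}=O(\delta)$ for $i\le2$.

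Since $\Phi_0=\log2-X^2+O(X^4)$ and $\Phi_1=4X+O(X^5)$, we have
\[
\Psi_{10}=4\eta+O(\delta),\qquad \Psi_{20}=-1+O(\delta),\qquad \Psi_{30}=O(\delta).
\]
We expand the exponential in $Z$, taking \eqref{nusmall} into account, and get
\begin{equation}\label{Z}
\begin{gathered}
Z_{00}=2+O(\delta),\qquad Z_{10}=8\eta+O(\delta),\\
Z_{20}=Z_{00}\left(\Psi_{20}+8\eta^2+O(\eta\delta)\right)=-2+O(\delta).
\end{gathered}
\end{equation}
The coefficient of $X^2$ in \eqref{Psi} is
$2\Psi_{20}=9\eta\Psi_{30}+Z_{20}+O(\e)$. By \eqref{Z} this means that
$(2-Z_{00})\Psi_{20}=16\eta^2+O(\eta\delta)$, and so
\begin{equation}\label{Z00}
Z_{00}=2+16\eta^2+O(\eta\delta).
\end{equation}

\step{Step 4 - The terms which are linear in $Y$.} We have
$\pa_YZ=Z\,\pa_Y(\phi+\nu)$, $\chi_{01}=\chi_{21}=0$ and $\chi_{11}=2$. Up to errors
$O(\e\delta)=O(\eta\delta^2)$, the coefficients of $Y$, $XY$ and $X^2Y$ in
\eqref{Psi} are
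\begin{align*}
\phi_{01}&=\eta\phi_{11}+Z_{00}\phi_{01},\\
2\phi_{11}&=4\eta\phi_{21}+Z_{00}(\phi_{11}+\nu_{11})+Z_{10}\phi_{01}+2\gamma_1,\\
3\phi_{21}&=9\eta\phi_{31}+Z_{00}(\phi_{21}+\nu_{21})+Z_{10}(\phi_{11}+\nu_{11})
+Z_{20}\phi_{01}.
\end{align*}
The first relation gives $\phi_{01}=-\eta\phi_{11}+O(\delta^2)$. By \eqref{first},
\eqref{nusmall} and \eqref{Z}, the third one gives
\[
\phi_{21}=9\eta\phi_{31}+8\eta\phi_{11}-2\phi_{01}+O(\delta^2)
=\eta\phi_{11}+o(\eta\delta).
\]
We insert these two formulas in the second relation. Using \eqref{Z00},
\eqref{nu11} and \eqref{first}, we conclude that
\[
-2\gamma_1=(4+16-8)\,\eta^2\phi_{11}+2\nu_{11}+o(\delta^2)
=-48\pi\lambda\,b\delta+16\,b\delta+o(\delta^2).
\]
Since $b=\alpha\delta$, this is the formula for $\gamma_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tmain}]
Let $\e=1/\tau$ be small. By Proposition \ref{pfix} the functions $\gamma_1$ and
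$\gamma_2$ are continuous on the rectangle $\Pi$. By Proposition \ref{pred},
$\gamma_2$ is positive on the side $\alpha=\frac1{2\pi}$ and negative on the side
$\alpha=\frac2\pi$, while $\gamma_1$ is negative on the side $\lambda=\frac1{6\pi}$
and positive on the side $\lambda=\frac2{3\pi}$. Under these sign conditions the
Poincar\'e--Miranda theorem \cite{Mi} provides a point $(\alpha,\lambda)\in\Pi$ at
which $\gamma_1=\gamma_2=0$. Proposition \ref{pred} forces $\alpha=\frac1\pi+o(1)$
and $\lambda=\frac1{3\pi}+o(1)$, and by \eqref{par} this is the stated behavior of
$b$ and $\delta$.

For these parameters \eqref{ansatz} is a solution of \eqref{vmu} which is smooth in
$\cH$. So $v$ and
\[
u=\tau e^{v+\mu}=\tau\zeta^{-1}We^{\phi+\nu}
=\frac{2\tau h}{\zeta^2+\frac1{16\delta^2}|x'|^4}\;e^{\eta\Phi_1+\phi+\nu}
\]
solve \eqref{KS} and are smooth up to $t=T$ for $x\ne0$. They have the form
\eqref{ss} with $\kappa=2+k=2+O(\delta)$, the profiles being their values at $s=1$.
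The function $\sqrt\zeta\,\na v=Sv$ is continuous on $\Ob$, so $(1+|y|)|\na V|$ is
bounded.

By Lemma \ref{lsob} we have $|\phi|+|\nu|\le C\delta r\le C\sqrt\delta$, hence the
last exponential is $1+O(\tau^{-1/3})$ uniformly in $\cH$. Replacing $\zeta$ with
$s+bx_3^2$ changes the denominator by a factor $1+O(\delta)$. At $s=1$ this proves
\eqref{shape}. At $s=0$ it shows that
\[
A(0,0,1)=\frac{2\tau}{b}(1+o(1)),\qquad A(1,0,0)=8\tau\delta^2(1+o(1)),
\]
and the quotient is $(4b\delta^2)^{-1}(1+o(1))=\frac{\tau^2}{12}(1+o(1))$. Finally,
$A(e)$ is the limit of $R^2U(y_0+Re)$ as $R\to\infty$, for every $y_0\in\R^3$ and
every unit vector $e$. Since $A$ is not constant, $U$ is not radial about $y_0$.
\end{proof}

\begin{remark}
The diffusion of the chemical is small, but the construction cannot do without it.
It produces the term $3\pi\lambda$ in Proposition \ref{pred}, which is responsible
for the change of sign of $\gamma_1$. The dimension enters the linear theory through
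the positive constant $\frac14$ in \eqref{drift}.
\end{remark}

\section{Appendix}
We collect here the standard facts which were needed above. The first one is a
weighted form of the Sobolev and interpolation inequalities.

\begin{lemma}\label{lsob}
Let $\theta$ be fixed and $\e$ be small. With constants independent of
$\e,\alpha,\lambda$, every smooth function $f$ on $\Ob$ satisfies
\[
|f|_{M-2}\le Cr\|f\|_M,\qquad
\|f\|_{M-1}\le a\|f\|_M+C_a\|f\|_0\quad\text{for all }a>0 .
\]
Moreover, if $|f|\le r^{1/2}$ and $|f|_2\le r$ in $\Ob$, then $|f|_1\le Cr^{3/4}$.
\end{lemma}

\begin{proof}
Let $R_0=(\theta\delta)^{-1/2}$. We cover $\Omega$, with bounded overlap, by its
intersections with the following sets: $\{|\xi|<2R\}$ with $R=1$; the shells
$\{R<|\xi|<4R\}$ with $R=1,2,4,\dots$ and $R\le R_0/8$; and $\{|\xi|>R\}$ with
$R=R_0/8$. On each piece $r$ is comparable to $R$. After the change of variable
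$\xi\mapsto\xi/R$ the pieces are bounded domains with uniformly Lipschitz boundary,
the $\cD^\beta$ are comparable to the ordinary derivatives, and $d\sigma$ is
comparable to $R^{-2}$ times the Lebesgue measure. On such domains the inequalities
\[
\|f\|_{C^{M-2}}\le C\|f\|_{H^M},\quad
\|f\|_{H^{M-1}}\le a\|f\|_{H^M}+C_a\|f\|_{L^2},\quad
\|f\|_{C^1}^2\le C\|f\|_{C^0}\|f\|_{C^2}
\]
hold with uniform constants, see \cite[Chapters 4 and 5]{AF}. Scaling back we obtain
the three claims.
\end{proof}

For the second one we recall the interior Schauder estimate
\cite[Chapter 8]{Kr}. Let $a>0$, and let $w$ be a bounded solution of
$w_t-a\Delta w+gw=f$ in $B_{2R}\times(t_0-4R^2,t_0)$, where $f$ and $g$ belong to
the parabolic H\"older space of non-integer order $l>0$. Then $w$ belongs to the
space of order $l+2$ on the closure of $B_R\times(t_0-R^2,t_0)$, and its norm is
bounded by a constant times the sum of $\sup|w|$ and of the norm of $f$. The final
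time $t_0$ is included, so the estimate applies near every point of $\cH$.

\begin{lemma}\label{lfred}
Let $\e,\alpha,\lambda,\theta$ be fixed.
\begin{itemize}
\item[a)] Every symmetric solution of \eqref{e1}--\eqref{e2} of class $C^3(\Ob)$
belongs to $C^\infty(\Ob)$.
\item[b)] If $\cL(F,c)=0$ has no nonzero admissible solution, then $\cL(F,c)=f$ has
an admissible solution for every smooth symmetric $f$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\cC^l$ be the Banach space of the symmetric functions on $\cH$ which are
invariant under parabolic dilations and are locally of parabolic H\"older order $l$,
with the norm taken on $\{\frac12\le\zeta\le2\}$. The intersection of these spaces
consists of the symmetric functions in $C^\infty(\Ob)$. Recall that
$D-aP=\zeta(\pa_t-a\Delta)$.

If $\phi,\nu\in\cC^l$ with $l>2$ solve \eqref{e1}--\eqref{e2}, the Schauder estimate
gives first $\phi\in\cC^{l+2}$ and then $\nu\in\cC^{l+1}$. Iterating we obtain a).
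In the same way, every solution in $\cC^l$ of $\cL(F,c)=f$ is smooth if $f$ is.

To prove b) we check that $1+D-aP$ is an isomorphism of $\cC^{l+2}$ onto $\cC^l$ for
every $a>0$. It is injective by \eqref{maxp}. At $s=1$ the equation $(1+D-aP)w=f$ is
\[
-a\Delta w+\tfrac12\,y\cdot\na w+\zeta^{-1}w=\zeta^{-1}f\qquad\text{in }\R^3 .
\]
We solve it in large balls centered at the origin, with zero boundary data. The
solutions are symmetric, and they are bounded by $\sup|f|$ because of the maximum
principle. In the limit we get a bounded solution in $\R^3$. Its dilation invariant
extension solves $w_t-a\Delta w+\zeta^{-1}w=\zeta^{-1}f$ for $s>0$, so it belongs to
$\cC^{l+2}$.

The operator $L$ differs from $(1+D-\e P,\,1+D-P)$ by terms which involve only $F$
and $SF$, and these are compact from $\cC^{l+2}$ to $\cC^l$. Hence $L$ is a Fredholm
operator of index zero. Take $l=\frac52$, so that the three independent conditions
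\eqref{norma} are continuous on $\cC^{l+2}$. Imposing them and adding the three
unknowns $k,\gamma_1,\gamma_2$ leaves the index equal to zero. The kernel consists
of smooth functions, so it is trivial by assumption. Therefore $\cL$ is onto, and
smooth data have smooth preimages.
\end{proof}

\end{document}
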